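\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cx}{\mathbb C}
\newcommand{\half}{\mathbb H}
\newcommand{\reals}{\mathbb R}
\newcommand{\Rhat}{\widehat{\reals}}
\newcommand{\bs}{\backslash}
\newcommand{\bdry}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Obar}{\overline O}
\newcommand{\Nt}{\widetilde N}
\newcommand{\Pt}{\widetilde P}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\PSL}{\operatorname{PSL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\smallskip\noindent{\bf\boldmath #1 }\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hfill\rule{2mm}{2.5mm}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
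\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{\bf Geodesic planes in hyperbolic 3-manifolds with degenerate ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a hyperbolic 3-manifold with finitely generated fundamental group, and let $M^*$ be the interior of its convex core. We show that if $M$ is acylindrical, then every geodesic plane in $M^*$ is closed or dense, whether or not $M$ is geometrically finite. Disks and cylinders that end on a degenerate end are harmless; in particular, no topological hypothesis is needed when the limit set is the whole sphere. The dichotomy also holds on a nonempty open set of quasifuchsian manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper removes the assumption of geometric finiteness from the rigidity theorem for geodesic planes in acylindrical hyperbolic 3-manifolds.

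\head{Planes and the convex core.}
Let $M=\Gamma\bs\half^3$ be a complete, oriented hyperbolic 3-manifold, where $\Gamma$ is a discrete, torsion-free subgroup of $G=\PSL_2(\cx)$ with limit set $\Lambda\subset S^2$. We write $M^*$ for the interior of the convex core $\Gamma\bs\hull(\Lambda)$. We assume that $M^*\neq\emptyset$, or equivalently that $\Gamma$ is Zariski dense.

A circle $C\subset S^2$ determines a {\em geodesic plane} $P\subset M$, the image of $\hull(C)$. The set $P^*=P\cap M^*$ is nonempty exactly when $C$ {\em separates} $\Lambda$, meaning that there are limit points on both sides of $C$. We then call $P^*$ a plane in $M^*$.

McMullen, Mohammadi and Oh proved that every plane in $M^*$ is closed or dense when $M$ is acylindrical and convex cocompact \cite{MMO2}. Benoist and Oh extended this to geometrically finite acylindrical manifolds \cite{BO}. Here we ask only that $\Gamma$ be finitely generated.

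\head{Ends.}
Suppose $\Gamma$ is finitely generated, and let $M_0$ be the complement of small, disjoint horoball neighborhoods of the cusps of $M$. By the tameness theorem \cite{Ag}, \cite{CG}, there is a compact core $N\subset M_0$ such that each component of $M_0-N$ is a product $S\times(0,\infty)$ over a subsurface $S\subset\bdry N$. We may take $N\subset M^*$. The closures of these components are the {\em ends} of $M$. An end is {\em geometrically finite} if it meets the convex core in a compact set, and {\em degenerate} otherwise.

Let $\bdry_fN$ be the part of $\bdry N$ that faces the cusps and the geometrically finite ends. We say $M$ is {\em relatively acylindrical} if every disk and every $\pi_1$-injective cylinder, mapped into $N$ with boundary in $\bdry_fN$, can be deformed into $\bdry_fN$ as a map of pairs. When $M$ is geometrically finite we have $\bdry_fN=\bdry N$, and this is the hypothesis of \cite{MMO2} and \cite{BO}.

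Our main result is:

\begin{theorem}\label{thm:main}
Let $M$ be a relatively acylindrical hyperbolic 3-manifold with finitely generated fundamental group. Then every geodesic plane in $M^*$ is closed or dense in $M^*$.
\end{theorem}

\begin{cor}\label{cor:cases}
Let $\Gamma$ be finitely generated. Every plane in $M^*$ is closed or dense if
\begin{enumerate}
\item the compact core of $M$ is acylindrical; or
\item $\Lambda=S^2$; or
\item $\Gamma$ is a singly degenerate surface group with no accidental parabolics.
\end{enumerate}
\end{cor}

In case (2) we have $M^*=M$. This case includes all doubly degenerate surface groups and all totally degenerate free groups. The injectivity radius need not be bounded below, and cusps and compressible ends are allowed.

The closed planes behave as in the convex cocompact case.

\begin{theorem}\label{thm:closed}
Under the hypotheses of Theorem \ref{thm:main}, every closed plane in $M^*$ has nonelementary fundamental group. There are only countably many of them, and any infinite sequence of distinct closed planes converges to $M^*$ in the Hausdorff topology.
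\end{theorem}

\head{Beyond the acylindrical case.}
Inside a degenerate end, the topology of $M$ plays no role.

\begin{theorem}\label{thm:end}
Let $M$ be any hyperbolic 3-manifold with finitely generated fundamental group. Each degenerate end has a neighborhood $\cE'$ such that every plane $P$ is either dense in $M$ or meets $\cE'$ in a closed subset of $\cE'$.
\end{theorem}

Rigidity also survives small deformations.

\begin{theorem}\label{thm:stable}
Let $\Gamma$ be finitely generated with $\Lambda=S^2$. Then the conclusions of Theorems \ref{thm:main} and \ref{thm:closed} hold for $\rho(\Gamma)\bs\half^3$ whenever $\rho:\Gamma\to G$ is close enough to the inclusion and has discrete, torsion-free image.
\end{theorem}

Doubly degenerate groups arise as limits of quasifuchsian groups \cite{Th}. Thus there is a nonempty open set of quasifuchsian manifolds in which every plane in $M^*$ is closed or dense. On this set, the question posed in \cite[\S1]{MMO2} has a positive answer.

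\head{Orbits of circles.}
Let $\cC=G/H$, $H=\PSL_2(\reals)$, be the space of oriented circles, and let $\cC^*$ be the open set of circles that separate $\Lambda$. The results on planes in $M^*$ come from:

\begin{theorem}\label{thm:circles}
For the groups in Theorems \ref{thm:main} and \ref{thm:stable}, an invariant subset of $\cC^*$ is either dense in $\cC^*$ or a finite union of orbits that are closed in $\cC^*$.
\end{theorem}

\head{Remarks.}
\begin{enumerate}
\item The topological hypothesis in Theorem \ref{thm:main} cannot be omitted, since some quasifuchsian manifolds contain planes with wild closures \cite[App.~A]{MMO1}. Finite generation cannot be omitted either, even when $\Lambda=S^2$ (\S\ref{sec:def}). Nor can $M^*$ be replaced by $M$ \cite{Zh}.
\item When $M$ has finite volume, Theorem \ref{thm:main} is a result of Ratner and Shah \cite{Ra}, \cite{Sh}.
\item The closest earlier work on degenerate ends is a preprint of Mj \cite{Mj}. It treats manifolds without cusps whose ends are all degenerate and incompressible, and shows that a {\em minimal} closed union of planes is an immersed surface or all of $M$. Its method, based on Cannon--Thurston maps, is different from ours. Mj also suggested that rigidity might set in for sufficiently degenerate quasifuchsian groups, as Theorem \ref{thm:stable} confirms.
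\end{enumerate}

\head{Discussion of the proofs.}
The arguments of \cite{MMO1} and \cite{MMO2} run on a compact set to which horocycles return at a thick set of times. In \S\ref{sec:thick} we show that such a set exists under a soft condition: each plane should return to a fixed compact set along sequences tending to three different points at infinity. In \S\ref{sec:dense} we deduce the dichotomy from this condition, using Margulis's method of minimal sets \cite{Mar} in the form developed in \cite{MMO1} and \cite{MMO2}.

The new difficulty is that most of a plane might escape into a degenerate end. The central result, Theorem \ref{thm:half}, says that a half-plane which goes deep into such an end crosses every level surface. Its proof plays two facts against each other. First, half-planes that miss a level surface cannot cross so as to enclose part of the limit set, because the preimage of the surface is connected. Second, the thick part of the end has only polynomial growth (\S\ref{sec:growth}). This gives enough recurrence to run Margulis's argument on a space of {\em geometric limits}, where the half-planes are found to accumulate on every plane. In particular, they cross.

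Planes that stay out of the degenerate ends are handled in \S\ref{sec:acyl}, by the covering theorem and a linking argument. This is the only place where acylindricity is used.

\head{Question.}
We do not determine which cylindrical manifolds satisfy the dichotomy. For a quasifuchsian manifold, is it enough that the two conformal boundaries lie far apart in the curve complex?

\section{Branching and thick sets}\label{sec:thick}

In this section we show that returns in three directions, with no control on their frequency, force thick recurrence.

\head{Notation.}
The groups $A$, $U$ and $V$ consist of the maps
\[
a_t(z)=e^tz,\qquad u_t(z)=z+t,\qquad v_t(z)=z+it\qquad(t\in\reals),
\]
and $V_\pm=\{v_t:\pm t\ge0\}$. We identify $\hull(\Rhat)$ with the upper half-plane $\half^2$, and write $o\in\half^3$ for the point corresponding to $i$. A {\em half-plane} is the convex hull of a closed circular arc, or its image in $M$.

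\head{Thick sets.}
Let $H$ act continuously, on the right, on a locally compact metrizable space $X$. Following \cite{MMO2}, call a nonempty, compact, $A$-invariant set $W\subset X$ {\em thick} if there is a $k>1$ such that, for all $w\in W$ and $r>0$, the set of return times
\[
T(w)=\{t\in\reals: wu_t\in W\}
\]
contains a point with $r\le|t|\le kr$.

\begin{theorem}\label{thm:thick}
Let $O\subset X$ be a nonempty open set with compact closure. Suppose that for every $x\in\Obar$, the set $\{h(i):h\in H,\ xh\in O\}$ accumulates on at least three points of $\bdry\half^2$. Then $\Obar H$ contains a thick set.
\end{theorem}

\head{Proof.}
We may replace $O$ by $O\cdot\operatorname{SO}(2)$. Let $B=UA$ be the group of affine maps $b(z)=\lambda(b)z+\beta$ with $\lambda(b)>0$ and $\beta\in\reals$. For each $x\in\Obar$ there are two distinct points of $\reals$ which are limits of points $b(i)$ with $xb\in O$.

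We use compactness of $\Obar$ twice. First, there is a finite set $B_1\subset B$, on which $\lambda\le1/2$, such that $xB_1$ meets $O$ for every $x\in\Obar$. Choose a compact interval $I\ni0$ that is mapped into itself by $B_1$. Second, there are an $\eta>0$ and a finite set $B_2\supset B_1$, on which $\lambda\le1/2$, such that for every $x\in\Obar$ we can find $b,b'\in B_2$ with
\[
xb,\,xb'\in O\quad\text{and}\quad d(b(I),b'(I))\ge\eta.
\]

For $x\in\Obar$, let $\Xi(x)$ be the set of all limits $\xi=\lim g_n(0)$, where $g_n=b_1\cdots b_n$, $b_j\in B_2$, and $xg_n\in\Obar$ for all $n$. These sets lie in a fixed interval $[-R,R]$. By the first choice every $\Xi(x)$ meets $I$. By the second, it therefore contains two points at distance at least $\eta$. We also have
\[
\xi\in g_n(\Xi(xg_n))\subset\Xi(x),
\]
and the ratios $\lambda(g_{n+1})/\lambda(g_n)$ lie in a finite subset of $(0,1)$. This has two consequences.
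\begin{enumerate}
\item There is a $k$ such that for $\xi\in\Xi(x)$ and $0<r<\eta/2$, some $\xi'\in\Xi(x)$ satisfies $r\le|\xi'-\xi|\le kr$.
\item The points $xu_\xi a_{-t}$, with $\xi\in\Xi(x)$ and $t\ge0$, lie in a compact subset of $\Obar H$. Indeed, when $e^{-t}=\lambda(g_n)$ we have $u_\xi a_{-t}=g_nu_s$ with $s=g_n^{-1}(\xi)\in[-R,R]$.
\end{enumerate}

Fix $x$, and let $W$ be the set of all limits $w=\lim xu_{\xi_n}a_{-t_n}$ with $\xi_n\in\Xi(x)$ and $t_n\to\infty$. By (2), it is nonempty, compact and $A$-invariant. Given $w$ and $r$, use (1) to choose $\xi_n'\in\Xi(x)$ so that $s_n=e^{t_n}(\xi_n'-\xi_n)$ satisfies $r\le|s_n|\le kr$. Since $xu_{\xi_n'}a_{-t_n}=xu_{\xi_n}a_{-t_n}u_{s_n}$, any limit point of $s_n$ lies in $T(w)$.
\qed

\head{Branching planes.}
Let $O\subset M$ be open. We say the plane attached to $C$ {\em branches in $O$} if the points of $\hull(C)$ lying over $O$ accumulate on at least three points of $C$. We call $O$ a {\em trap} if every half-plane that comes within distance $1$ of $\Obar$ meets $O$.

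\begin{lemma}\label{lem:trap}
If $O$ is a trap, then every plane that meets $\Obar$ branches in $O$.
\end{lemma}

\head{Proof.}
Let $p\in\hull(C)$ lie over $\Obar$. There are three half-planes in $\hull(C)$, at distance $1$ from $p$, whose closed arcs at infinity are disjoint. Let $\Pi$ be one of them. It contains a point $p'$ over $O$. It also contains a half-plane at distance $1$ from $p'$ and at distance at least $1$ from $\bdry\Pi$. Repeating, we find points over $O$ that tend to infinity in $\Pi$.
\qed

\section{From branching to density}\label{sec:dense}

In this section $\Gamma$ need not be finitely generated. We will prove:

\begin{theorem}\label{thm:local}
Let $O$ be an open set with compact closure in $M^*$, and suppose every plane that meets $\Obar$ branches in $O$. Let $E\subset\cC$ be $\Gamma$-invariant, with an accumulation point whose plane meets $\Obar$. Then $\overline E$ contains every circle that meets $\Lambda$.
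\end{theorem}

\begin{cor}\label{cor:global}
Let $O$ be an open set with compact closure in $M^*$. If every plane that meets $M^*$ branches in $O$, then the conclusions of Theorems \ref{thm:main}, \ref{thm:closed} and \ref{thm:circles} hold for $M$.
\end{cor}

\head{Proof.}
Choose a compact set $K\subset\half^3$ that projects onto $\Obar$. The circles whose hulls meet $K$ form a compact subset of $\cC^*$ that meets every orbit. Branching also implies that each $C\in\cC^*$ meets $\Lambda$. Thus an invariant set $E\subset\cC^*$ which is not dense has no accumulation point in $\cC^*$, and is a finite union of closed, discrete orbits. This gives Theorems \ref{thm:circles} and \ref{thm:main}. It also shows that any infinite family of closed planes has dense union, which gives the Hausdorff convergence.

Now suppose $\Gamma C$ is closed and discrete in $\cC^*$. Only finitely many translates of $\hull(C)$ meet $K$, so the stabilizer $\Gamma^C$ acts cocompactly on the part of $\hull(C)$ over $\Obar$. Hence $\Gamma^C$ has at least three limit points, and is nonelementary. Since $C$ is determined by three fixed points of elements of $\Gamma$, there are only countably many such circles.
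\qed

\head{Sweeping.}
We will use the following result \cite[Cor.~4.2]{MMO1}; see also \cite[Prop.~3.1]{BO}.

\begin{theorem}\label{thm:sweep}
Let $\Gamma\subset G$ be discrete and Zariski dense. If the union of a family of circles contains a nonempty open subset of $\Lambda$, then the orbit of one of them is dense in the set of all circles that meet $\Lambda$.
\end{theorem}

\head{Minimal sets.}
The next result is the argument of \cite[\S7]{MMO2}, arranged so that it applies to an arbitrary $G$-space. We need this generality in \S\ref{sec:half}, so we give the proof.

\begin{theorem}\label{thm:drift}
Let $G$ act continuously, on the right, on a locally compact metrizable space $Z$. Let $X\subset Z$ be closed and $H$-invariant, and let $W\subset X$ be thick. Suppose that for each $w\in W$:
\begin{enumerate}
\item[(a)] there are $s_n,t_n\in T(w)$ and $g_n\to\id$ in $G-U$ with $wu_{s_n}g_n=wu_{t_n}$;
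\item[(b)] there are $s_n\in T(w)$ and $g_n\to\id$ in $G-H$ with $wu_{s_n}g_n\in X$.
\end{enumerate}
Then $X$ contains $yV_+$ or $yV_-$ for some $y\in W$.
\end{theorem}

\head{Proof.}
Let $Y\subset X$ be minimal among the closed $U$-invariant sets that meet $W$, and let $Y_0=Y\cap W$. Each point of $Y_0$ has a dense $U$-orbit in $Y$, and $AV$ normalizes $U$. So for any $g\in AV$ and any closed $U$-invariant set $Y'$,
\begin{equation}\label{eq:min}
Y_0g\cap Y'\ne\emptyset\quad\Longrightarrow\quad Yg\subset Y'.
\end{equation}

We will use thickness as follows. Let $y_n\in Y_0$, and let $\phi_n\to0$ be nonzero, vector-valued polynomials of degree at most $2$ with $\phi_n(0)=0$. Choose $r_n\to\infty$ with $\max_{|t|\le r_n}|\phi_n(t)|=1$. Along a subsequence, $\phi_n(r_nt)$ converges to a nonzero polynomial vanishing at $0$. Take $\delta$ small and $\tau_n\in T(y_n)$ with $\delta r_n\le|\tau_n|\le k\delta r_n$. Along a further subsequence, $y_nu_{\tau_n}$ converges in $Y_0$, and $\phi_n(\tau_n)$ has a nonzero limit that is as small as we like.

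\smallskip
{\em Step 1. There is a one-parameter semigroup $L\subset AV$ with $YL\subset Y$.}
The set $\{l\in AV:Yl\subset Y\}$ is a closed semigroup, so it is enough to find nontrivial elements of it tending to $\id$. By (a) we have $y_n\in Y_0$ and $g_n\to\id$ in $G-U$ with $y_ng_n\in Y$. If $g_n\in AVU$ infinitely often, we are done by (\ref{eq:min}).

Otherwise write $g_n=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, suppressing the index on the entries, and put
\[
\alpha(t)=a-tc,\qquad q(t)=\Im\big((b-td)\overline{\alpha(t)}\big).
\]
Since $g_n\notin AVU$, the polynomial $\phi_n(t)=(tc,\,q(t)-q(0))$ is nonzero. Choose $\tau_n$ as above. For a suitable real $\sigma_n$ we have
\[
u_{-\tau_n}g_nu_{\sigma_n}=
\begin{pmatrix}\alpha(\tau_n)& iq(\tau_n)/\overline{\alpha(\tau_n)}\\ c&*\end{pmatrix}.
\]
The leading coefficient of $q$ is $\Im(d\bar c)=O(r_n^{-2})$. Since $r_nc$ is bounded and $d\to1$, this gives $\Im(r_nc)\to0$. Thus $\lim\alpha(\tau_n)$ is real, and these matrices converge to a small element $l\ne\id$ of $AV$. As $y_ng_nu_{\sigma_n}\in Y$, the set $Y_0l$ meets $Y$, and so $Yl\subset Y$.

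\smallskip
{\em Step 2. There are arbitrarily small $s\ne0$ with $Yv_s\subset X$.}
By (b) we have $y_n\in Y_0$ and $g_n\to\id$ in $G-H$ with $y_ng_n\in X$. The circle $g_n(\Rhat)$ has an equation $\Im z=p_0+p_1\Re z+p_2|z|^2$, whose real coefficients tend to $0$ but do not all vanish. If $p(t)=p_0+p_1t+p_2t^2$, then $u_{-t}g_n(\Rhat)$ is given by
\[
\Im z=p(t)+p'(t)\Re z+p_2|z|^2.
\]
If $p$ is constant for infinitely many $n$, then $g_nH=v_{p_0}H$ and we are done by (\ref{eq:min}). Otherwise choose $\tau_n$ using $\phi_n=p-p(0)$. Then $p'(\tau_n)\to0$, so $u_{-\tau_n}g_nH\to v_sH$ with $s\ne0$ small. Thus $Y_0v_s$ meets $X$, and $Yv_s\subset X$.

\smallskip
{\em Step 3.}
The group $AV$ acts affinely on $AV/A\cong\reals$. Since $YL\subset Y$ and $XA=X$, the closed set $\Sigma=\{s:Yv_s\subset X\}$ is $L$-invariant. It contains $0$ as a non-isolated point. If $L$ moves $0$, then $\Sigma$ contains an interval with endpoint $0$. If not, then $L\subset A$, and the $L$-orbits of the points from Step 2 give the same conclusion. Say $[0,s_0]\subset\Sigma$, and let $y_0\in Y_0$. Then $y_0a_{-t}v_s\in X$ for $0\le s\le e^ts_0$. Any limit point $y\in W$ of $y_0a_{-t}$, as $t\to\infty$, satisfies $yV_+\subset X$.
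\qed

\head{Proof of Theorem \ref{thm:local}.}
Let $X'\subset X\subset Z=\Gamma\bs G$ be the closed $H$-invariant sets corresponding to the accumulation points of $E$ and to $\overline E$. Apply Theorem \ref{thm:thick} to the part of $X'$ lying over $O$. We obtain a thick set $W\subset X'$ whose planes all meet $M^*$.

Condition (b) holds with $s_n=0$, by the definition of $X'$. Since $W$ is compact and $T(w)$ is unbounded, we can find $g_n\to\id$ with $wu_{s_n}g_n=wu_{t_n}$, where $s_n,t_n\in T(w)$ and $|s_n-t_n|\ge1$. If $g_n$ were in $U$, then $wU$ would be periodic and $wA$ would be unbounded. So (a) holds as well.

By Theorem \ref{thm:drift}, $\overline E$ contains a family of circles that fills one side of a circle separating $\Lambda$. Now apply Theorem \ref{thm:sweep}.
\qed

\section{The growth of a degenerate end}\label{sec:growth}

Let $\cE=S\times[0,\infty)$ be a degenerate end of a manifold $M$ with finitely generated fundamental group. In this section we bound the growth of its geometric limits.

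For a point $y$ in a hyperbolic 3-manifold, consider the points that can be joined to $y$ by a path of length at most $r$ along which the injectivity radius exceeds $\eps$. Let $n_\eps(y,r)$ be the largest number of such points with mutual distances greater than $\eps$.

\begin{theorem}\label{thm:growth}
For each $\eps>0$ there is a polynomial $p_\eps$ with the following property. If $x_n\to\infty$ in $\cE$, and $(M,x_n)$ converges geometrically to a hyperbolic 3-manifold $M'$, then
\begin{equation}\label{eq:growth}
n_\eps(y,r)\le p_\eps(r)\quad\text{for all $y\in M'$ and $r>0$.}
\end{equation}
\end{theorem}

For incompressible ends, polynomial growth was conjectured by McMullen and proved by Brock, Canary and Minsky, with a sharp exponent \cite{BCM}. We give a short argument that also covers compressible ends.

\head{Sweepouts.}
Let $\widehat\cE=\widehat S\times[0,\infty)$ be obtained by adding to $\cE$ the parts of the cusps that lie vertically above it, so $\widehat S$ is a surface of finite type. We use the geometric tameness theorem of Bonahon and Canary \cite{Bo}, \cite{Ca1}:
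\begin{quote}
{\em There are simplicial hyperbolic surfaces $f_n:\widehat S\to\widehat\cE$ that leave every compact subset of $M$ and are properly homotopic in $\widehat\cE$ to $\widehat S\times\{0\}$.}
\end{quote}
The induced metrics have curvature at most $-1$. So by the Ahlfors--Schwarz lemma, $f_n$ is $1$-Lipschitz for some hyperbolic metric $\sigma_n$ of finite area on $\widehat S$.

The next lemma is a weak form of the interpolation in \cite{Ca2}.

\begin{lemma}\label{lem:sweepout}
There is a constant $\mathcal A$ with the following property. Given $R$, for all $x\in\cE$ outside a compact set, the ball $B=B(x,R)$ carries a family of sets $\Omega_t\subset B$, $0\le t\le1$, which is continuous in $L^1$, runs from $\emptyset$ to $B$, and has perimeter at most $\mathcal A$ in $B$.
\end{lemma}

\head{Proof.}
Take $x$ so far out that $B$ lies in $\widehat\cE$, far from $\widehat S\times\{0\}$. Choose $\mu$, smaller than the Margulis constant, so that the $\mu$-thin part of $M$ misses $B$. The components of its preimage in $\half^3$ are convex. For $n$ large, the homotopy from $\widehat S\times\{0\}$ to $f_n$ has odd degree over $B$. Cutting off the cusps, we regard it as a homotopy of a compact surface whose boundary stays in the $\mu$-thin part.

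We next triangulate the two ends of this homotopy, with one vertex on each boundary circle. Triangulate $S\times\{0\}$ once and for all, and use two triangles for each vertical annulus attached to it. Straightening this surface keeps it in a fixed neighborhood of $\widehat S\times\{0\}$, and so away from $B$.

For the other end, take a pants decomposition of $(\widehat S,\sigma_n)$ of bounded length, as provided by Bers. Cut it along the boundaries of the $\mu$-thin annuli. This yields a triangulation with a number of triangles bounded in terms of $S$, in which each triangle either has diameter at most $D(\mu)$ in the universal cover or lies in a $\mu$-thin annulus. For $n$ large the thin annuli map into the $\mu$-thin part of $M$, because $f_n$ is $\pi_1$-injective as a map to $\widehat\cE$. We may also assume $d(f_n(\widehat S),B)>D(\mu)$. Then each triangle lifts into a convex set that misses the preimage of $B$, so $f_n$ can be straightened without crossing $B$.

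After subdividing, the two triangulations have the same number of vertices. They are then related by isotopies and flips \cite{Ha}. Straighten the homotopy along this family of triangulations. At each flip, pass across the corresponding geodesic tetrahedron by sliding a new vertex from one diagonal to the other. The result is a homotopy $h_t$, of odd degree over $B$, through surfaces made of a bounded number of geodesic triangles. Each triangle has area at most $\pi$. Let $\Omega_t$ be the set of points of $B$ over which $(h_s)_{0\le s\le t}$ has odd degree. Its boundary in $B$ lies in the image of $h_t$.
\qed

\head{Proof of Theorem \ref{thm:growth}.}
A finite configuration counted by $n_\eps(y,r)$ persists in nearby manifolds, up to an arbitrarily small change in $r$. So it suffices to bound $n_\eps(y,r)$ when $B(y,r+\eps)$ lies in a ball $B$ as in Lemma \ref{lem:sweepout}. All constants below depend only on $\eps$ and $\mathcal A$.

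Let $\delta=\eps/4$. Among the points that can be reached from $y$ as in the definition of $n_\eps(y,r)$, choose a maximal $\delta$-separated set containing $y$. Join two of its points when their distance is at most $3\delta$. We obtain a connected graph of bounded degree $d$, with at least $n_\eps(y,r)$ vertices. It has a spanning tree $\mathcal T$, rooted at $y$, of depth $\ell\le r/\delta+1$.

For a vertex $v$, let $\theta_t(v)$ be the proportion of the embedded ball $B(v,\eps)$ occupied by $\Omega_t$. Let $\chi_t(v)\in\{0,1\}$ be a nearest integer to $\theta_t(v)$. These balls have bounded overlap, and the balls at adjacent vertices share a definite volume. By the relative isoperimetric inequality, there is therefore an integer $m$ such that, for all $t$,
\[
\sum_v|\theta_t(v)-\chi_t(v)|\le m,
\]
and $\chi_t$ changes value across at most $m$ edges.

Suppose $\mathcal T$ contains a subdivided, rooted binary tree of height $k$, with $2^k$ leaves. The number of leaves below any of its edges is a power of $2$. Summing the jumps of $\chi_t$ along the paths from its root, we see that the sum of $\chi_t$ over its leaves is a sum of at most $m+1$ terms $\pm2^j$, $0\le j\le k$. There are at most $(2k+3)^{m+1}$ such numbers. On the other hand, the sum of $\theta_t$ over the leaves takes every value in $[0,2^k]$. Hence
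\[
2^k\le2m(2k+3)^{m+1},
\]
and $k$ is bounded.

Define the order of a vertex to be the largest height of such a binary tree among it and its descendants. At most one child of a vertex has the same order as its parent. Thus the vertices of maximal order form a path, and deleting this path leaves at most $d(\ell+1)$ trees of smaller order. By induction on the order, the number of vertices of $\mathcal T$ is bounded by a fixed polynomial in $\ell$.
\qed

\section{Half-planes in a degenerate end}\label{sec:half}

In this section we prove the main geometric result, and deduce Theorem \ref{thm:end}. The manifold $M$ is only assumed to have finitely generated fundamental group.

\begin{theorem}\label{thm:half}
Let $\cE=S\times[0,\infty)$ be a degenerate end of $M$. There is a $t_0$ such that any half-plane that comes within distance $2$ of $S\times[t_0,\infty)$ meets $S\times\{t\}$ for every $t\ge0$.
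\end{theorem}

\begin{cor}\label{cor:half}
For $t_0$ large, the open unit neighborhood $O$ of $S\times\{t_0\}$ is a trap with compact closure in $M^*$. Every plane that meets $S\times[t_0,\infty)$ branches in $O$.
\end{cor}

\head{Proof.}
The distance to the boundary of the convex core tends to infinity along $\cE$. Now apply Theorem \ref{thm:half} and Lemma \ref{lem:trap}.
\qed

\head{Proof of Theorem \ref{thm:end}.}
Let $\cE'=S\times(t_0,\infty)$. If $P\cap\cE'$ is not closed in $\cE'$, then the corresponding orbit $\Gamma C$ has an accumulation point whose plane meets $\cE'$, and hence meets $O$. By Theorem \ref{thm:local}, $\overline{\Gamma C}$ contains every circle that meets $\Lambda$. The planes of these circles cover $M$.
\qed

The rest of this section is devoted to the proof of Theorem \ref{thm:half}.

\head{Setup.}
The end $\cE$ lifts isometrically to a degenerate end of the cover determined by the image of $\pi_1(S)$. So we may assume that $\pi_1(S)\to\Gamma$ is onto. Then the preimage in $\half^3$ of each level surface $S\times\{t\}$ is connected, and accumulates on all of $\Lambda$.

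Suppose the theorem is false. Then there are points $x_n\to\infty$ in $\cE$ and half-planes $\Pi_n$, passing within distance $2$ of $x_n$, such that each $\Pi_n$ misses some level surface. We may assume that $\inj(x_n)$ is bounded below. Otherwise, along a subsequence, $\Pi_n$ enters Margulis tubes that exit $\cE$. A tube cannot contain a half-plane, so we can move $x_n$ to a point where $\Pi_n$ meets the boundary of the tube.

\head{Marked circles.}
A {\em marked circle} is a pair $(C,I)$, where $C\in\cC$ and $I\subset C$ is nonempty, compact and connected. With the Hausdorff topology on $I$, these form a locally compact $G$-space. We record a half-plane by the pair $(C,I)$ for which it is the hull of $\overline{C-I}$. Let $E_n$ be the $\Gamma$-orbit of a marked circle representing $\Pi_n$.

A {\em lens} is a Jordan curve $\alpha\cup\alpha'$ made of two closed circular arcs with the same endpoints; a circle is a special case. The basic observation is this:
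\begin{equation}\label{eq:lens}
\parbox{0.85\textwidth}{\em If $(C,I)$ and $(C',I')$ belong to $E_n$, then no lens with $\alpha\subset C-I$ and $\alpha'\subset C'-I'$ separates $\Lambda$.}
\end{equation}
Indeed, $\hull(\alpha)\cup\hull(\alpha')$ is a bent plane that spans the lens and misses the preimage of a level surface. That preimage lies on one side of it.

\head{The space of limits.}
Consider all pairs $z=(\Gamma_z,E_z)$, where $\Gamma_z\subset G$ is discrete and torsion-free, and $E_z$ is a closed, $\Gamma_z$-invariant set of marked circles. Give both factors the Chabauty topology. Let $\inj(z)$ be the injectivity radius of $\Gamma_z\bs\half^3$ at the image of $o$. This function is continuous, and the sets $\{\inj\ge\eps\}$ are compact. So the pairs form a locally compact metrizable space. The group $G$ acts by
\[
zg=(g^{-1}\Gamma_zg,\ g^{-1}E_z),
\]
and $\Gamma_z$ fixes $z$.

Choose $g_n\in G$ so that $g_n(o)$ lies over $x_n$. Pass to a subsequence such that $(\Gamma,\overline{E_n})g_n$ converges to a pair $z_0$, and set
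\[
Z=\overline{z_0G}.
\]
The bound (\ref{eq:growth}) passes to geometric limits, so it holds in $\Gamma_z\bs\half^3$ for all $z\in Z$. Also, each $z\in Z$ is a limit of translates of the pairs $(\Gamma,\overline{E_n})$. We call these the {\em approximants} of $z$. They satisfy (\ref{eq:lens}).

Let $\cL_z$ be the set of circles $C$ such that $(C,\{\xi\})\in E_z$ for some point $\xi$. This set is closed and $\Gamma_z$-invariant. Similarly,
\[
X=\{z\in Z:\Rhat\in\cL_z\}
\]
is closed and $H$-invariant. Note that $zg\in X$ if and only if $g(\Rhat)\in\cL_z$.

\begin{lemma}\label{lem:proper}
For every $z\in Z$, the limit set of $\Gamma_z$ is $S^2$, and $\cL_z\ne\cC$.
\end{lemma}

\head{Proof.}
If $\Gamma_z$ had a domain of discontinuity, a half-space would embed in $\Gamma_z\bs\half^3$, contrary to (\ref{eq:growth}). So its limit set is $S^2$. Since loxodromic fixed points persist, the limit sets of the approximants converge to $S^2$.

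Suppose $\cL_z=\cC$. Take four circles that cross in pairs, with no three through a point, and choose a marked point on each. There are six pairs, and each marked point is a crossing point for at most one pair. So some pair crosses at two points, neither of which is the marked point of either circle. These two circles contain a lens whose arcs avoid their respective marked points. The lens persists in the approximants, where it eventually separates the limit set. This contradicts (\ref{eq:lens}).
\qed

\begin{lemma}\label{lem:isolated}
If $C\in\cL_z$ has a nonelementary stabilizer in $\Gamma_z$, then $C$ is not an isolated point of $\cL_z$.
\end{lemma}

\head{Proof.}
Let $(C,\{\xi\})\in E_z$. Choose a hyperbolic element $\gamma\in\Gamma_z$ that preserves $C$ but does not fix $\xi$. In the approximants, choose $(C_j,I_j)\to(C,\{\xi\})$ and $\gamma_j\to\gamma$. For $j$ large, $I_j$ and $\gamma_jI_j$ are disjoint, and $C_j$ separates the limit set. So (\ref{eq:lens}) shows that $\gamma_jC_j\ne C_j$.

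Let $\cN$ be a small compact neighborhood of $C$ in $\cC$. The orbit of $C_j$ under $\langle\gamma_j\rangle$ cannot stay in $\cN$. To see this, use coordinates in which $\gamma_j$ fixes $0$ and $\infty$. If $C_j$ misses one of these points, its orbit is unbounded in $\cC$. If not, it is a line through $0$, and some power of $\gamma_j$ turns it through an angle in $[\pi/2,3\pi/2]$.

Thus there are integers $m_j$ such that $\gamma_j^{m_j}C_j$ lies in $\cN$, but its image under $\gamma_j$ or $\gamma_j^{-1}$ does not. Let $C'\in\cN$ be a limit point of these circles. Since $\gamma C=C$, we have $C'\ne C$. Finally, $\xi$ is not a fixed point of $\gamma$, so the spherical diameter of $\gamma_j^mI_j$ tends to zero uniformly in $m$. Hence $C'\in\cL_z$.
\qed

\head{A thick set of limits.}
Fix $\eps_0$ well below the Margulis constant. In any hyperbolic 3-manifold, the set $\{\inj\le\eps_0\}$ lifts to a disjoint union of tubes and horoballs. None of these contains a half-plane. So every half-plane contains a point where $\inj>\eps_0$.

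It follows that $X\ne\emptyset$. Indeed, $\Pi_n$ passes near $x_n$, so $E_{z_0}$ contains a pair $(C,I)$ with $I\ne C$. Choose $h_j\in G$ with $h_j(\Rhat)=C$ and $\inj(z_0h_j)>\eps_0$, such that $h_j(o)$ converges to a point of $C-I$. Then the diameter of $h_j^{-1}(I)$ tends to zero, and any limit point of $z_0h_j$ lies in $X$.

It also follows that $\{z\in X:\inj(z)>\eps_0\}$ satisfies the hypothesis of Theorem \ref{thm:thick}. Thus $X$ contains a thick set $W$.

\begin{lemma}\label{lem:returns}
Conditions (a) and (b) of Theorem \ref{thm:drift} hold for every $w\in W$.
\end{lemma}

\head{Proof.}
Let $k$ be the thickness constant and let $\kappa=4k+1$. For each $t\in T(w)$ and $r>0$, there is a $t'\in T(w)$ with $r\le|t'-t|\le kr$. Start from $t=0$ and apply this with $r=\kappa^{n-1},\ldots,\kappa,1$, keeping both $t$ and $t'$ at each step. We obtain $2^n$ points of $T(w)\cap[-\kappa^n,\kappa^n]$ with mutual distances at least $1$.

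For each such $t$, the path $wu_ta_s$, $0\le s\le s_0=n\log\kappa$, stays in $W$. It ends at $wa_{s_0}u_\tau$ with $|\tau|\le1$. So in $\Gamma_w\bs\half^3$, all the points $u_t(o)$ are joined to $a_{s_0}(o)$ by paths of length $O(n)$ along which $\inj>\eps$, where $\eps$ depends only on $W$. By (\ref{eq:growth}), they are covered by a number of $\eps$-balls that is polynomial in $n$. Hence, as $n\to\infty$, two of the $2^n$ frames $\Gamma_wu_t$ become arbitrarily close. That is, there are $s_n,t_n\in T(w)$ with $|s_n-t_n|\ge1$, and $g_n\to\id$, such that
\[
\gamma_n=u_{s_n}g_nu_{-t_n}\in\Gamma_w.
\]
In particular $wu_{s_n}g_n=wu_{t_n}$. The injectivity radius is bounded below on $wA$, so $\Gamma_w\cap U$ is trivial. Therefore neither $\gamma_n$ nor $g_n$ lies in $U$ for $n$ large. This proves (a).

If $g_n\notin H$ infinitely often, it also proves (b). Otherwise $\gamma_n\in\Gamma_w\cap H$ for $n$ large, and we claim this group is nonelementary. If not, it is cyclic. In a discrete, infinite cyclic subgroup of $H$, the nonzero lower left entries are bounded away from $0$. Since $\gamma_n$ and $g_n$ have the same lower left entry, $\gamma_n$ is eventually upper triangular. It then has the same diagonal as $g_n$. Its translation length thus tends to zero, so it is eventually zero. This gives $\gamma_n\in U$, a contradiction.

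So the stabilizer of $\Rhat$ in $\Gamma_w$ is nonelementary, and (b) follows from Lemma \ref{lem:isolated}.
\qed

\head{Proof of Theorem \ref{thm:half}.}
By Theorem \ref{thm:drift}, there is a $y\in X$ such that $\cL_y$ contains a family of parallel lines filling one side of $\Rhat$. The limit set of $\Gamma_y$ is $S^2$, so Theorem \ref{thm:sweep} gives $\cL_y=\cC$. This contradicts Lemma \ref{lem:proper}.
\qed

\section{Relatively acylindrical manifolds}\label{sec:acyl}

In this section we complete the proof of the main theorem. Let $M$ be relatively acylindrical, with finitely generated fundamental group.

Enlarge the core $N\subset M^*$ so that it is bounded, in each degenerate end, by a level $S\times\{t_0\}$ as in Corollary \ref{cor:half}. Let $\Nt\subset\half^3$ be its preimage. It remains to treat the planes that do not enter the degenerate ends.

\begin{theorem}\label{thm:acyl}
Suppose $C$ separates $\Lambda$, and its plane meets no degenerate component of $M_0-N$. Then $\hull(C)\cap\Nt$ accumulates on at least three points of $C$.
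\end{theorem}

\head{Regions.}
Let $M_f$ be the union of the closed cusp neighborhoods and the geometrically finite ends. It deformation retracts onto $M_f\cap N=\bdry_fN$. We call the components of its preimage in $\half^3$ {\em regions}. They form a locally finite family of disjoint closed sets, and they miss the interior of $\Nt$. Relative acylindricity says that:
\begin{enumerate}
\item[(i)] each region is simply connected; and
\item[(ii)] no nontrivial element of $\Gamma$ preserves two different regions.
\end{enumerate}
The stabilizer $\Delta$ of a region $R$ is finitely generated, and it acts cocompactly on $Q=R\cap\Nt$. We write $Q^D$ for the closed $D$-neighborhood of $Q$.

\begin{lemma}\label{lem:bounded}
For each $D$, the sets $R'\cap Q^D$, where $R'\ne R$ is a region, have uniformly bounded diameter.
\end{lemma}

\head{Proof.}
Write $Q^D=\Delta K$ with $K$ compact. Only finitely many regions meet $K$, so only finitely many $\Delta$-orbits of regions meet $Q^D$. By (ii), the regions $\gamma^{-1}R'$, $\gamma\in\Delta$, are distinct. So each $R'$ meets only finitely many of the sets $\gamma K$.
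\qed

\begin{lemma}\label{lem:cover}
If $R$ is not a horoball, then $\Nt\cap\hull(Q)\subset Q^D$ for some $D$.
\end{lemma}

\head{Proof.}
In this case $M$ has a geometrically finite end, so it has infinite volume, and $\Delta$ is nonelementary. The set $\hull(Q)$ projects into a bounded neighborhood of the convex core of $M_1=\Delta\bs\half^3$. By tameness, the noncuspidal part of this neighborhood is covered by a compact set and arbitrarily small neighborhoods of the degenerate ends of $M_1$.

The covering theorem \cite{Ca2} states that, when $M$ has infinite volume, each degenerate end of $M_1$ has a neighborhood on which $M_1\to M$ is finite-to-one. The preimage of $N$ meets such a neighborhood in a bounded set. Otherwise, lifting paths of bounded length in $N$ would give a point of $N$ with infinitely many preimages there. Since the preimage of $N$ is noncuspidal, $\Nt\cap\hull(Q)$ has bounded image in $M_1$.
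\qed

\head{Proof of Theorem \ref{thm:acyl}.}
Let $\Pt=\hull(C)$. By assumption it is covered by $\Nt$ and the regions. Suppose the accumulation set $L\subset C$ of $\Pt\cap\Nt$ has at most two points.

Let $J$ be a component of $C-L$. Each point of $J$ has a neighborhood in $\Pt$ which is a half-plane missing $\Nt$. These half-planes all lie in one region $R$, which cannot be a horoball. We claim that for some $D$,
\begin{equation}\label{eq:qc}
\hull(\overline J)\subset R\cup Q^D.
\end{equation}
Indeed, any interior point of $\hull(\overline J)$ lies on a geodesic with both ends in $J$. If the point is not in $R$, it lies on a segment $\sigma$ with endpoints in $Q$ and interior disjoint from $R$. By Lemma \ref{lem:cover}, $\sigma\cap\Nt$ lies a bounded distance from $Q$. The rest of $\sigma$ consists of subsegments in other regions, with endpoints in $\Nt$. These have bounded length by Lemma \ref{lem:bounded}. This proves (\ref{eq:qc}).

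If $C-L$ has two components, they determine regions $R_1$ and $R_2$. The geodesic joining the points of $L$ lies in
\[
(R_1\cup Q_1^D)\cap(R_2\cup Q_2^D).
\]
By Lemma \ref{lem:bounded}, this set is bounded unless $R_1=R_2$. So in all cases there is a single region $R$ with $\Pt\subset R\cup Q^D$.

We finish with a linking argument, in the spirit of \cite[\S2]{MMO2}. Since $C$ separates $\Lambda$, it separates the fixed points of some loxodromic element of $\Gamma$. Represent this element by a loop in the interior of $N$. The loop lifts to a path $\lambda$ that joins the fixed points and misses $R$. A large circle $c\subset\Pt$ has odd linking number with $\lambda$, and its distance from $\lambda$ is as large as we like.

Divide $c$ into arcs of length at most $1$, and move each vertex that is not in $R$ to a nearest point of $Q$. If an arc was not contained in $R$, its new endpoints lie in $R\cap Q^{D+1}$, at distance at most $2D+1$. Since $R$ is connected and $\Delta$ acts cocompactly on $R\cap Q^{D+1}$, they can be joined in $R$ by a path of uniformly bounded diameter. We obtain a loop $c'\subset R$ that is homotopic to $c$ with uniformly bounded tracks. Thus $c'$ also links $\lambda$. But by (i), $c'$ is contractible in $R$, which misses $\lambda$. This is a contradiction.
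\qed

\head{Proof of Theorems \ref{thm:main}, \ref{thm:closed} and \ref{thm:circles} for $M$.}
Let $O$ be an open set, with compact closure in $M^*$, that contains $N$ and the traps of Corollary \ref{cor:half}. By that corollary and Theorem \ref{thm:acyl}, every plane that meets $M^*$ branches in $O$. Apply Corollary \ref{cor:global}.
\qed

\head{Proof of Corollary \ref{cor:cases}.}
We check (i) and (ii) in each case.

In case (1), the components of the preimage of $\bdry N$ are planes whose stabilizers intersect trivially. Each plane is cut along lines into lifts of $\bdry_fN$ and lifts of the surfaces facing degenerate ends. This gives (i). The latter surfaces have negative Euler characteristic, so no nontrivial element preserves two boundary lines of one of their lifts. This gives (ii).

In case (2) there are no geometrically finite ends, so the regions are disjoint horoballs. In case (3) the inclusion $\bdry_fN\subset N$ is a homotopy equivalence, so there is just one region, and it is simply connected.
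\qed

\section{Deformations and examples}\label{sec:def}

In this final section we prove Theorem \ref{thm:stable}, and show that finite generation is needed in Theorem \ref{thm:main}.

\head{Proof of Theorem \ref{thm:stable}, and of Theorem \ref{thm:circles} for $\rho(\Gamma)$.}
Choose $N$ as in \S\ref{sec:acyl}. Since $\Lambda=S^2$, the complement of $N$ consists of cusps and degenerate ends. No half-plane lies in a cusp, so by Theorem \ref{thm:half} every half-plane meets $N$. Choose an open ball $B\subset\half^3$ whose image contains $N$, and which meets $\gamma B$ for each $\gamma$ in a finite generating set.

The half-planes whose boundary geodesic passes within distance $1$ of $\overline B$ form a compact family. Each of them meets $\gamma B$ for some $\gamma\in\Gamma$. So finitely many $\gamma$ suffice, and for $\rho$ near the inclusion each of them meets $\rho(\Gamma)B$. Any half-plane within distance $1$ of $\overline B$ contains a member of this family. Thus the image $O$ of $B$ in $M_\rho=\rho(\Gamma)\bs\half^3$ is a trap.

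Next, $\overline B$ lies in the interior of the convex hull of finitely many loxodromic fixed points of $\Gamma$. So $\Obar\subset M_\rho^*$ for $\rho$ near the inclusion. Finally, $\rho(\Gamma)B$ is still connected, so it meets the hull of every circle that separates the limit set of $\rho(\Gamma)$. By Lemma \ref{lem:trap}, every plane that meets $M_\rho^*$ branches in $O$. Apply Corollary \ref{cor:global}.
\qed

\head{Example: a wild plane with $\Lambda=S^2$.}
Let $\Sigma\times\reals$ be the Fuchsian manifold over a closed hyperbolic surface $\Sigma$. Let $\lambda\subset\Sigma$ be a minimal geodesic lamination that is not a closed curve. As observed in \cite[App.~A]{MMO1}, the vertical plane over a geodesic is as wild as the geodesic itself; over a leaf of $\lambda$, its closure is $\lambda\times\reals$.

In the complement of $\lambda\times\reals$, choose inductively a sequence of embedded half-spaces whose disks at infinity have dense union in the conformal boundary. Make them so small that their lifts have mutual distances at least $1$. Remove their interiors, and glue the boundary planes in pairs by isometries. The result is a complete hyperbolic 3-manifold, with infinitely generated fundamental group, that still contains $\lambda\times\reals$ as a closed subset.

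Its universal cover is tiled by convex pieces, each with nowhere dense ideal boundary, and nested faces shrink to points. Hence every open disk in $S^2$ contains the ideal boundary of a tile, and $\Lambda=S^2$. The planes over the leaves of $\lambda$ are neither closed nor dense.

\end{document}
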